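\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\A{\mathbb A}
\def\M{\mathbb M}\def\Qb{\overline{\Q}}\def\cR{\mathcal R}\def\cP{\mathcal P}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\bG{\mathbf G}\def\bH{\mathbf H}\def\bB{\mathbf B}
\def\GL{{\rm GL}}\def\SO{{\rm SO}}\def\Sym{{\rm Sym}}\def\Gal{{\rm Gal}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Exterior and symmetric power $L$-functions]{Critical values of exterior and symmetric power $L$-functions of $\GL(n)$ over CM-fields}
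\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67 (Primary) 11F70, 11F75, 11F80, 11G18 (Secondary)}

\begin{abstract}
Let $\Pi$ be a cohomological, conjugate self-dual cuspidal representation of $\GL_n$ over a CM-field. For all $n$ and $k$, and for all weights outside finitely many hyperplanes, we determine up to an algebraic factor the critical values, to the right of the centre, of the $k$-th exterior and symmetric power $L$-functions of $\Pi$. They are the monomials in the periods of the standard $L$-function which Deligne's conjecture predicts. We obtain the same for every Langlands $L$-function of $\Pi$ if $n=3$, and for the $L$-functions attached to unitary Shimura varieties of any signature. The main new ingredient is a period relation for exterior squares, which comes from a cup product on $\SO_{2N+1}\times\SO_{2N}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
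\tableofcontents

\section*{Introduction}

\subsection*{Critical values of Langlands $L$-functions}
Deligne's conjecture \cite{Del} describes the critical $L$-values of a motive through its periods. Over a CM-field $F$, the periods of a regular motive determine those of all its tensor constructions by a simple rule, see \S\ref{s:mot}. For a cohomological cuspidal representation $\Pi$ of $\GL_n(\A_F)$ the conjecture therefore makes a prediction in which no motive appears: \emph{the critical values of the twisted standard $L$-function should determine those of every Langlands $L$-function $L(s,\Pi,r)$.}

Much is known when $r$ has degree at most two in the matrix entries. Harris \cite{Har} expressed standard $L$-values through Petersson norms on unitary groups. Building on \cite{Mah,GH}, Grobner and Lin \cite{GL} treated Asai $L$-functions and Rankin--Selberg $L$-functions of $\GL_n\times\GL_{n-1}$, and determined the archimedean factors. General Rankin--Selberg products are the subject of \cite{Lin1,Lin2,GHL}. In higher degree, Chen \cite{Che} proved Deligne's conjecture for all symmetric powers of modular forms of weight at least $5$, and for many tensor products of modular forms. He reaches these $L$-functions from Rankin--Selberg $L$-functions through identities between tensor products.

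That method cannot reach the exterior powers of $\GL_n$, because they are algebraically independent in the representation ring. For $n\geq 9$ and $3\leq k\leq n-3$ the function $L(s,\Pi,\Lambda^k)$ is also outside the Langlands--Shahidi list, and no integral representation of it is known. To our knowledge there has been no result on its critical values, unless $\Pi$ comes from smaller groups. Yet these are the $L$-functions which make up the zeta functions of unitary Shimura varieties. In this paper we prove the prediction for them, for generic weights.

\subsection*{Main results I: Exterior and symmetric powers}
Let $[F:\Q]=2d$ and let $\Sigma$ be a CM-type. We write $x\sim y$ if $x/y\in\Qb^\times$. At an embedding $\iota$, a unitary cohomological cuspidal $\Pi$ is induced from characters $(z/\bar z)^{a_{\iota,i}}$ with $a_{\iota,1}>\dots>a_{\iota,n}$, which we call its \emph{exponents}. Let $\chi$ be a Hecke character with components $(z/\bar z)^{b_\iota}$, where the $b_\iota$ all lie in $\Z$ or all in $\frac12+\Z$. It has CM-periods $q_\iota(\chi)$. All $L$-functions are normalized to have their centre at $s=\frac12$.

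If the exponents of $\Pi$ are far apart, there are periods $q_{\iota,i}\in\C^\times$, unique modulo $\Qb^\times$, such that
\[
L^S(s,\Pi\otimes\chi)\sim \pi^{dns}\prod_{\iota\in\Sigma}\prod_{i=1}^n\big(q_{\iota,i}\,q_\iota(\chi)\big)^{\sgn(a_{\iota,i}+b_\iota)}
\]
at all critical $s\geq1$, whenever all $|a_{\iota,i}+b_\iota|$ are large (Prop.\ \ref{p:RS}). For conjugate self-dual $\Pi$ this is a form of the results of \cite{Har,Lin2}. Under the hypotheses made there, $q_{\iota,i}^2$ is a quotient of two Petersson norms of holomorphic forms, up to CM-periods and a power of $\pi$. We view $q_\iota=(q_{\iota,i})_i$ as a point of the diagonal torus of $\GL_n(\C)$.

Call a representation of $\GL_n(\C)$ \emph{basic} if it is $\Lambda^k$, $\Sym^k$ or $(\Sym^k)^\vee$ for some $k\geq0$, twisted by a power of the determinant.

\begin{thmA}
Let $r$ be a basic representation of $\GL_n(\C)$, or the tensor product or the Cartan product of two basic representations. There is a finite union of affine hyperplanes in $\R^{n+1}$, depending only on $r$, with the following property. Let $F$ be any CM-field, let $\Pi$ be a cohomological conjugate self-dual cuspidal representation of $\GL_n(\A_F)$, and let $\chi$ be as above. Assume that no $(a_\iota,b_\iota)$ lies on one of the hyperplanes. Then at every critical point $s\geq1$
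\[
L^S(s,\Pi,r\otimes\chi)\ \sim\ \pi^{ds\dim r}\prod_{\iota\in\Sigma}\prod_{\lambda}\big(\lambda(q_\iota)\,q_\iota(\chi)\big)^{\sgn(\langle\lambda,a_\iota\rangle+b_\iota)},
\]
where $\lambda$ runs through the weights of $r$, with multiplicity.
\end{thmA}

For $n=3$ the theorem covers \emph{every} irreducible representation $r$. The hyperplanes are described in \S\ref{s:main}. If $0$ is not a weight of $r$, none of them contains $\{b=0\}$, so $\chi$ may be trivial. We make no assumption on ramification, on non-vanishing or on functoriality.

\subsection*{Main results II: A period relation for exterior squares}
What has to be added to the Rankin--Selberg theory is the case $r=\Lambda^2$, in all ranks. It holds without self-duality.

\begin{thmB}
Let $\Pi$ be a unitary cuspidal representation of $\GL_n(\A_F)$ which becomes cohomological after a twist by a real power of $\|\det\|$, and let $N\geq n\geq2$. Assume that $|a_{\iota,i}\pm a_{\iota,j}|\geq500N^2$ for all $\iota$ and all $i\neq j$. Put $s=4N+1$ if the exponents are integers, and $s=4N+2$ otherwise. Then
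\[
L^S(s,\Pi,\Lambda^2)\ \sim\ \pi^{dsn(n-1)/2}\prod_{\iota\in\Sigma}\prod_{i<j}(q_{\iota,i}\,q_{\iota,j})^{\sgn(a_{\iota,i}+a_{\iota,j})}.
\]
\end{thmB}

This $L$-value is the denominator of the Gelbart--Piatetski-Shapiro integral for $\SO_{2n+1}\times\GL_n$. We show that over a CM-field the integral is a cup product, and that its archimedean factor does not vanish.

To deduce Thm.\ A, we apply Thm.\ B to the representations $\Lambda^k\Pi$, which exist over an extension of $F$ by a theorem of Patrikis and Taylor \cite{PT}. A priori, $\Lambda^k\Pi$ has an unknown period $q_I$ for each subset $I$ of $\{1,\dots,n\}$ with $k$ elements. The decomposition of $\Lambda^2(\Lambda^k)$ gives the relations
\[
q_{J\cup\{x,y\}}\,q_J\sim q_{J\cup\{x\}}\,q_{J\cup\{y\}},
\]
and these force $q_I\sim\prod_{i\in I}q_i$.

\subsection*{Main applications I: Unitary Shimura varieties}
For simplicity let $F\subset\C$ be Galois over $\Q$, so that $\Sigma\subset\Gal(F/\Q)$. Let $\cR_\Pi$ be the compatible system of Galois representations attached to $\Pi$, and let $\cR_\Pi^g$ be its base change along $g$. For a signature $(r_g,n-r_g)_{g\in\Sigma}$ put
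\[
\mathcal H=\bigotimes_{g\in\Sigma}\Lambda^{r_g}\cR_\Pi^g .
\]
In Langlands's description of the zeta function of a unitary Shimura variety of this signature (see \cite{Kot}), the contribution of $\Pi$ is the $L$-function of a twist of $\mathcal H$ by a Hecke character. Put $q_{\bar\iota,i}=q_{\iota,n+1-i}^{-1}$. For a family $I=(I_g)$ of subsets of $\{1,\dots,n\}$ with $|I_g|=r_g$, let $a_{\iota,I}=\sum_g\sum_{i\in I_g}a_{\iota g,i}$ and $q_{\iota,I}=\prod_g\prod_{i\in I_g}q_{\iota g,i}$.

\begin{thmC}
Fix $F$, $n$ and the signature. If the exponents of $(\Pi,\chi)$ avoid a certain finite union of affine hyperplanes in $\R^{d(n+1)}$, then at every critical point $s\geq1$
\[
L^S(s,\mathcal H\otimes\chi)\ \sim\ \pi^{ds\rk\mathcal H}\prod_{\iota\in\Sigma}\prod_I\big(q_{\iota,I}\,q_\iota(\chi)\big)^{\sgn(a_{\iota,I}+b_\iota)}.
\]
\end{thmC}

\subsection*{Main applications II: Deligne's conjecture}
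We say that a motive \emph{satisfies Deligne's conjecture over $\Qb$} if its critical values to the right of the centre are non-zero algebraic multiples of Deligne's periods. Polarized systems are defined in \S\ref{s:sys}.

\begin{thmD}
Let $r$ be as in Thm.\ A. Let $\M$ be a motive of rank $n$ over $F$ whose $\ell$-adic realizations form a polarized system, with Hodge--Tate numbers given by the Hodge types. Assume that the exponents of $\M$ and $\chi$ avoid the hyperplanes of Thm.\ A. If the twists of $\M$ by algebraic Hecke characters satisfy Deligne's conjecture over $\Qb$, then so does $r(\M)\otimes\M(\chi)$.
\end{thmD}

\noindent{\it Remark on the scope of these results:} They fall short of Deligne's conjecture in four respects. The weights have to be generic. The central point is excluded. The relations hold over $\Qb$ and not over the field of coefficients. Finally, the periods in Thms.\ A--C are defined by standard $L$-values. Their comparison with motivic periods is the hypothesis of Thm.\ D. It is studied in \cite{Har,GHL}, and we do not prove it here.

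\section{Preliminaries}

\subsection{Regular representations and critical points}
We write $J_F$ for the set of complex embeddings of $F$. The group $\cP:=\C^\times/\Qb^\times$ is written additively, and $[x]$ is the class of $x$. It is a $\Q$-vector space.

A unitary cuspidal representation $\Pi$ of $\GL_n(\A_F)$ is called \emph{regular} if at each $\iota\in J_F$ it is induced from characters $(z/|z|)^{2a_{\iota,i}}$, where $a_{\iota,1}>\dots>a_{\iota,n}$ and all $a_{\iota,i}$ lie in one class of $\frac12\Z/\Z$. Then $\Pi\|\det\|^s$ is cohomological whenever $a_{\iota,i}+s\in\frac{n-1}2+\Z$, and all cohomological cuspidal representations arise in this way \cite{Clo}. The exponents at $\bar\iota$ are the negatives of those at $\iota$. By a \emph{character} we mean a regular representation of $\GL_1$. Since $F$ is a CM-field, there are characters with any prescribed exponents $(b_\iota)_{\iota\in\Sigma}$ in one class of $\frac12\Z/\Z$.

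Every $L$-function in this paper has a multiset of exponents at each $\iota$, and its $\Gamma$-factor is $\prod_{\iota\in\Sigma}\prod_a\Gamma_\C(s+|a|)$. From now on a \emph{critical point} is a critical point to the right of the centre, that is, a number $s$ with $s\equiv a \bmod\Z$ and $1\leq s\leq|a|$ for all exponents $a$. We call an object
\begin{itemize}
\item \emph{$\gamma$-spaced}, if its exponents at each $\iota$ have multiplicity one and differ by at least $\gamma$;
\item \emph{$\gamma$-critical}, if $|a|\geq\gamma$ for all its exponents $a$.
\end{itemize}
The finite set $S$ contains the archimedean and the ramified places. The unramified Euler factors at the points we use are non-zero algebraic numbers, so $[L^S(s)]$ does not depend on $S$.

\subsection{Period data}
A \emph{datum} $X$ of rank $n$ over $F$ assigns to each $\iota\in J_F$ a multiset $X_\iota$ of $n$ pairs $(a,q)\in\frac12\Z\times\cP$, such that $X_{\bar\iota}=-X_\iota$. We call the $a$ its exponents. If $r$ is a representation of $\prod_j\GL_{n_j}$ and $X_j$ has rank $n_j$, we get a datum $r(X_1,\dots,X_m)$ by evaluating the weights of $r$, as linear forms, on the pairs. This defines $X\otimes Y$, $\Lambda^kX$ and so on. Put
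\[
c(X):=\sum_{\iota\in J_F}\ \sum_{(a,q)\in X_\iota,\ a>0}q\ =\ \sum_{\iota\in\Sigma}\ \sum_{(a,q)\in X_\iota}\sgn(a)\,q .
\]
We say that an $L$-function with the exponents of $X$ \emph{has the periods of $X$} at $s$ if it is finite and non-zero there and
\[
[L^S(s)]=ds\rk X\cdot[\pi]+c(X).
\]
If no point is mentioned, we mean all critical points.

\subsection{Motives}\label{s:mot}
Let $\M$ be a pure motive over $F$ of rank $n$ and weight $w$, with coefficients in a number field inside $\C$. We use only its realizations, and extend the coefficients to $\Qb$. Let $\delta_\iota\in\cP$ be the determinant of the comparison map from Betti to de Rham cohomology at $\iota$, and put
\[
\kappa(\M):=\tfrac12\sum_{\iota\in J_F}\delta_\iota+\tfrac12dnw[\pi].
\]
This depends only on $\det\M$, and is additive for tensor products of motives of rank one.

The Hodge type $(p,w-p)$ has exponent $a=\frac w2-p$. Suppose that all Hodge numbers are at most one. Each line $H_\iota^{p,w-p}$ is a graded piece of de Rham cohomology, so it has a $\Qb$-rational basis. In these bases the infinite Frobenius $H_\iota^{p,w-p}\to H_{\bar\iota}^{w-p,p}$ is a number, whose class we write as $-2q$. The pairs $(a,q)$ form a datum $X(\M)$. The next lemma is a version of the calculations in \cite{Har,Lin1}.

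\begin{lem}\label{l:del}
Let $\M_1,\dots,\M_m$ have Hodge numbers at most one, and let $\M=r(\M_1,\dots,\M_m)$ be pure of weight $w$. Put $X=r(X(\M_1),\dots,X(\M_m))$. For critical $s$, Deligne's period of ${\rm Res}_{F/\Q}\M(s+\frac w2)$ has the class $ds\rk X\cdot[\pi]+c(X)+\kappa(\M)$.
\end{lem}

\begin{proof}
Put $t=s+\frac w2$. The period is a product over the places $\{\iota,\bar\iota\}$. Identify the invariants of the infinite Frobenius with the Betti space at $\iota$. The factor at this place is then $(2\pi i)^{t\rk X}$ times the determinant of
\[
\M_{B,\iota}\otimes\C\longrightarrow\big(\M_{dR,\iota}/{\rm Fil}^t\oplus\M_{dR,\bar\iota}/{\rm Fil}^t\big)\otimes\C .
\]
The Hodge components with $a>0$ map isomorphically onto the first summand and to zero in the second. Those with $a<0$ map to zero in the first summand, and by the infinite Frobenius onto the second. Computed in a tensor basis, the determinant thus has the class $\delta_\iota-2\sum_{(a,q)\in X_\iota,\,a<0}q$. Average this with the same expression for $\bar\iota$, and sum over the places.
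\end{proof}

\subsection{Characters and monomial representations}
A character $\chi$ becomes algebraic after a twist by a power of the norm. It then has a motive $\M(\chi)$ of rank one, and this construction is compatible with products and with base change \cite[Ch.\ I]{Sch}. Put $X(\chi):=X(\M(\chi))$. Its entry at $\iota$ is $(b_\iota,[q_\iota(\chi)])$, which defines $q_\iota(\chi)$. We have
\begin{equation}\label{e:func}
X(\chi\chi')=X(\chi)\otimes X(\chi'),\qquad X(\chi\circ N_j)_\iota=X(\chi)_{\iota\circ j},
\end{equation}
where $N_j$ is the norm along any embedding $j:F\to L$ of CM-fields. Characters of finite order have the zero datum. Also $\kappa(\M(\chi))=0$, because $\chi$ and $\chi^c$ have the same $\kappa$ and $\chi\chi^c$ has finite order. By Lem.\ \ref{l:del}, Blasius's theorem \cite{Bla} says that $L^S(s,\chi)$ has the periods of $X(\chi)$. We abbreviate $X\otimes X(\chi)$ to $X\otimes\chi$.

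\begin{lem}[Uniqueness]\label{l:uniq}
Let $X,Y$ be data with the same exponents, let $\gamma\geq2$ and $\kappa\in\cP$. Assume that any two different exponents at the same $\iota$ differ by at least $3\gamma$. Assume that $c(X\otimes\chi^2)=c(Y\otimes\chi^2)+\kappa$ for all characters $\chi$ with integral exponents such that $X\otimes\chi^2$ is $\gamma$-critical. Then $\kappa=0$, and for all $\iota$ and $a$ the sum of the $q$ paired with $a$ is the same in $X_\iota$ and in $Y_\iota$. In particular $X=Y$ if the exponents have multiplicity one.
\end{lem}

\begin{proof}
We may assume $\iota\in\Sigma$. There are two admissible $\chi$ with the same exponents at the other elements of $\Sigma$, such that $-2b_\iota$ lies in the gap just above $a$ for one and in the gap just below $a$ for the other. The two values of $c(X\otimes\chi^2)-c(Y\otimes\chi^2)$ differ by twice the difference of the two sums. So the sums agree, and then $\kappa=0$.
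\end{proof}

A regular representation is \emph{monomial} if it is automorphically induced \cite{AC} from a character $\xi$ of a cyclic CM-extension $L/F$. Its datum at $\iota$ is defined as the union of the $X(\xi)_{\iota'}$, for $\iota'$ above $\iota$. Every regular $\Pi$ has the same archimedean component as some monomial $\Pi_0$. As in \cite{GL}, we remove archimedean constants by comparing $\Pi$ with $\Pi_0$.

\begin{lem}\label{l:mon}
Let $\Pi_0,\Pi_0'$ be monomial, with data $X_0,X_0'$. Then $L^S(s,\Pi_0\times\Pi_0')$ and $L^S(s,\Pi_0,\Lambda^2)$ have the periods of $X_0\otimes X_0'$ and $\Lambda^2X_0$, respectively.
\end{lem}

\begin{proof}
The first function is the product of the Hecke $L$-functions of $(\xi\circ N)(\xi'\circ N)$ over the factors of $L\otimes_FL'$. The second is the product of the $L^S(s,\xi\xi^g)$ over the pairs $\{g,g^{-1}\}\subset\Gal(L/F)$ with $g^2\neq1$, and of one more factor if $\Gal(L/F)$ contains an involution $\theta$. That factor belongs to the character $\xi|_{\A_{L_0}^\times}\,\omega_{L/L_0}$ of the fixed field $L_0$ of $\theta$, whose pull-back to $L$ is $\xi\xi^\theta$. All these fields are CM-fields. Apply Blasius's theorem and \eqref{e:func} to each factor.
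\end{proof}

\subsection{Whittaker periods and two known theorems}
Let $\Pi$ be regular. Choose a cohomological twist, and a generator of the relative Lie algebra cohomology of its archimedean Whittaker model in the lowest degree $dn(n-1)/2$. Each Whittaker function of the finite part then gives a cohomology class. The Whittaker period $p(\Pi)$ is defined by the condition that the $\Qb$-valued functions give $p(\Pi)$ times $\Qb$-rational classes \cite{RS,GL}. If $\Pi_{0,\infty}\cong\Pi_\infty$, we use the same generator for both and put
\[
P(\Pi,\Pi_0):=[p(\Pi)]-[p(\Pi_0)].
\]
This does not depend on the generator. By \cite[Thm.\ 4.1]{RS} it does not depend on the cohomological twist, and it does not change if $\Pi$ and $\Pi_0$ are twisted by the same character.

\begin{thm}[Raghuram \cite{Rag}]\label{t:rag}
Let $\Pi,\Pi'$ be regular of ranks $n,n'$. If $s$ and $s+1$ are critical, then $[L^S(s+1,\Pi\times\Pi')]=[L^S(s,\Pi\times\Pi')]+dnn'[\pi]$.
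\end{thm}

The next statement is the quotient of the formulas of \cite[Thm.\ A]{GL} for $\Pi$ and for $\Pi_0$, both paired with $\chi_1\boxplus\dots\boxplus\chi_{n-1}$. If necessary, one first twists by a character with half-integral exponents.

\begin{thm}[Grobner--Lin]\label{t:GL}
Let $\Pi,\Pi_0$ be as above and $n\geq2$. Let $\chi_1,\dots,\chi_{n-1}$ be characters whose exponents satisfy $a_{\iota,j}>-b_{\iota,j}>a_{\iota,j+1}$ for $\iota\in\Sigma$, and such that $\frac32$ is critical for each $\Pi\otimes\chi_j$. Then
\[
\sum_j\big([L^S(\tfrac32,\Pi\otimes\chi_j)]-[L^S(\tfrac32,\Pi_0\otimes\chi_j)]\big)=P(\Pi,\Pi_0).
\]
\end{thm}

\section{Cup products with Eisenstein classes}

\subsection{A theorem for linear and orthogonal groups}
Let $N\geq2$. We consider split groups $H\subset G$ over $F$, a parabolic subgroup $Q=MU$ of $H$ with $M=\GL_{n_1}\times\dots\times\GL_{n_k}$ and $\sum n_j=N$, and numbers $s_j\in\frac12\Z$. There are two cases.
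\begin{itemize}
\item \emph{Linear case:} $G=\GL_{N+1}$, $H=\GL_N$, $s_j-s_{j+1}\geq N$ and $s_k\geq1$.
\item \emph{Orthogonal case:} $G=\SO_{2N+1}$, $H=\SO_{2N}$, $k=1$ and $s_1\geq2N$.
\end{itemize}
Let $\tau=\bigotimes_j\tau_j\|\det\|^{s_j}$ with $\tau_j$ regular. For the exponents $a$ of $\tau_j$ we require $a+s_j\in\frac{N-1}2+\Z$ in the linear case, and $a+s_j\in\Z$ in the orthogonal case.

An \emph{auxiliary representation} is a regular $\Psi$ which is supercuspidal at some finite place $v_0$, and which is of the following kind. In the linear case it has rank $N+1$ and exponents in $\frac N2+\Z$. In the orthogonal case it has rank $2N$ and exponents $\pm c_1,\dots,\pm c_N\in\frac12+\Z$ at each $\iota$, and $L^S(s,\Psi,\Lambda^2)$ has a pole at $s=1$.

We call $\Psi$ \emph{adapted} to $\tau$ if the following holds at each $\iota$, for the $N$ exponents $a$ of the $\tau_j$ and the exponents $c$ of $\Psi$. Firstly, $|a+c|>s_1$ for all $a$ and $c$. Secondly, in the linear case the numbers $-c$ and $a$ alternate, and in the orthogonal case they can be numbered so that $c_1>|a_1|>c_2>\dots>c_N>|a_N|$. Put
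\[
\Theta(\tau):=\frac{\prod_jL^S(\frac12+s_j,\Psi\times\tau_j)}{\prod_{i<j}L^S(1+s_i-s_j,\tau_i\times\tau_j^\vee)},\qquad\text{resp.}\qquad\Theta(\tau):=\frac{L^S(\frac12+s_1,\Psi\times\tau_1)}{L^S(1+2s_1,\tau_1,\Lambda^2)}.
\]
All these Euler products converge absolutely, so $\Theta(\tau)\neq0$.

\begin{thm}\label{t:cup}
Let $\Psi$ be adapted to $\tau$. Let $\tau'$ be obtained from $\tau$ by replacing $\tau_1$ with a regular $\tau_1'$ which has the same archimedean component. Then
\[
[\Theta(\tau)]-[\Theta(\tau')]=P(\tau_1,\tau_1').
\]
\end{thm}

The linear case is a variant of \cite{Mah}, \cite[Thm.\ 2.6]{GL} and \cite{Che}. We prove both cases together, after two lemmas.

\begin{lem}\label{l:aux}
There are auxiliary representations with any prescribed distinct exponents of the required form at the $\iota\in\Sigma$.
\end{lem}

\begin{proof}
Let $m$ be the rank. Composing $F$ with real cyclotomic fields, we find a cyclic CM-extension $L'/F$ of degree $2m$. Let $L$ be its subfield of degree $m$ over $F$. We induce $\Psi$ from a character $\xi$ of $L$ with the given exponents.

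In the orthogonal case let $\theta\in\Gal(L/F)$ be the involution, $L_0$ its fixed field, and $\nu$ a quartic character of $L_0$ belonging to $L'/L_0$. We take $\xi=\xi_1(\xi_1^\theta)^{-1}(\nu\circ N_{L/L_0})$. Here $\xi_1$ is a unitary Hecke character which has the required component at one archimedean place in each $\theta$-orbit, and is trivial at the other. The restriction of $\xi$ to $\A^\times_{L_0}$ is $\nu^2=\omega_{L/L_0}$. Hence $\zeta^S_{L_0}(s)$ is one of the factors in the proof of Lem.\ \ref{l:mon}, and $L^S(s,\Psi,\Lambda^2)$ has a pole at $s=1$.

Let $v_0$ be an odd place, inert in $L$, at which all data are unramified, and let $\mathfrak p$ be the prime of $L$ above it. Choose a generator $x$ of the residue field extension. In the orthogonal case we take a square root of a primitive element of the residue field of $L_0$, so that $x^\theta=-x$. Multiply $\xi$, resp.\ $\xi_1$, by a character of finite order which induces on $(1+\mathfrak p)/(1+\mathfrak p^2)$ the additive character defined by $x$. Then $\xi_{\mathfrak p}$ has trivial stabilizer in $\Gal(L/F)$, so $\Psi_{v_0}$ is supercuspidal.
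\end{proof}

\subsection{Non-vanishing at the archimedean places}
Consider the connected complex group $\bG=G_\infty\times H_\infty$ and its diagonal subgroup $\bH=H_\infty$. Let $\g\supset\h$ be their Lie algebras and $K\supset K_H$ maximal compact subgroups. The subgroup $\bH$ is spherical, and $b:=\dim_\C\bH$ is the number of positive roots of $\bG$. So there is a Borel subgroup $\bB$, with Lie algebra $\mathfrak b$ and nilradical $\mathfrak n$, such that $\g=\mathfrak b\oplus\h$.

Let $V$ be the smooth principal series of $\bG$ which is unitarily induced from $t\mapsto t^\lambda\bar t^{\mu}$. We assume that $\lambda-\rho$ and $\mu-\rho$ are integral, and that $\lambda$ and $-\mu$ lie in the same open Weyl chamber. Then $V$ is irreducible \cite{Duf}. Let $E$ be the irreducible finite-dimensional representation whose dual has the infinitesimal character of $V$. By \cite[III.3.3]{BW}, the lowest non-zero group $H^q(\g,K;V\otimes E)$ is the one with $q=b$, and it is one-dimensional.

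\begin{lem}\label{l:arch}
Let $Z$ and $\ell$ be non-zero continuous $\bH$-invariant linear forms on $V$ and $E$. Then the map $H^b(\g,K;V\otimes E)\to H^b(\h,K_H;\C)$ given by restriction and $Z\otimes\ell$ is non-zero.
\end{lem}

For general linear groups, see \cite{Sun,LLS}. The reduction to trivial coefficients and the integral over the open orbit are ideas from these papers.

\begin{proof}
Let $V_0$ be the direct summand of $V\otimes E$ with the generalized infinitesimal character of the trivial representation. It carries all the cohomology. By the translation principle it is the irreducible unitary principal series with parameter $(\rho,-\rho)$. Let $Z_0$ be the restriction of $Z\otimes\ell$ to $V_0$.

\emph{Step 1: $Z_0\neq0$.} Let $\mathcal U$ be the complexified enveloping algebra of the real Lie algebra $\g$. Let $\mathcal M$ be its quotient by the left ideal generated by $\h$ and by the kernel of the infinitesimal character of $E$. This is a semisimple, locally finite $\h$-module. It is spanned by the image of the enveloping algebra $\mathcal U_1$ of the first factor $G_\infty$, so $\mathcal M^\h$ is the image of $\mathcal U_1^{H_\infty}$.

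The algebra $\mathcal U_1^{H_\infty}$ is generated by the centres of the enveloping algebras of $G_\infty$ and $H_\infty$ \cite{Kno}. On the generator of $\mathcal M$, the second of these acts through the centre belonging to the second factor of $\bG$. So both act by scalars, and $\mathcal M^\h$ is spanned by the generator. The proper submodules of $\mathcal M$ are therefore those without $\h$-invariants, and $\mathcal M$ has only one simple quotient.

Since $\bH$ is reductive, there is an invariant vector $e\in E$ with $\ell(e)\neq0$. So the simple quotient is $E$. The module $\mathcal UZ$ inside the dual of $V$ is a non-zero quotient of $\mathcal M$. Hence there is a $\mathcal U$-map $\mathcal UZ\to E$ with $Z\mapsto e$. The composite $\mathcal UZ\otimes E^*\to E\otimes E^*\to\C$ takes $Z\otimes\ell$ to $\ell(e)\neq0$. Thus $Z\otimes\ell$ has a non-zero component with trivial generalized infinitesimal character. This component is $Z_0$.

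\emph{Step 2: An invariant form on $V_0$.} Realize $V_0$ as induced from the character $\rho^{-1}\bar\rho$ of $\bB$, and put $\Lambda(f)=\int_{\bH}f(h)\,dh$. Each $f$ is bounded by a multiple of the spherical vector $f_0>0$ of $\Ind_\bB^\bG\mathbf 1$. Computing Harish-Chandra's function $\Xi$ on the open $\bH$-orbit in $\bB\backslash\bG$, we find that $(\int_\bH f_0)^2$ is a constant multiple of $\int_\bH\Xi$.

The last integral converges. Indeed, in the Cartan decomposition of $\bH$ its integrand is bounded by a polynomial in $\log t$ times $\prod_\alpha\max(|\alpha(t)|,|\alpha(t)|^{-1})^{-1/2}$. Here $\alpha$ runs through the roots of $G_\infty$ which are not roots of $H_\infty$, and these span the character space of the torus of $H_\infty$. So $\Lambda$ is a continuous invariant form on $V_0$.

\emph{Step 3: The cohomology class.} Let $\g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Then $\mathfrak p\otimes\C\cong\g$ as complex $K$-modules, and likewise for $\h$. By \cite[II.3.1]{BW} we get $H^b(\g,K;V_0)={\rm Hom}_K(\Lambda^b_\C\g,V_0)$. Let $v$ span $\Lambda^b\mathfrak n$. Choose a non-degenerate $\bG$-invariant bilinear form on $\g$, extend it to a form $B$ on $\Lambda^b\g$, and choose a $K$-invariant Hermitian norm on $\Lambda^b\g$. For $\eta\in\Lambda^b\g$ put
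\[
f_\eta(g):=B(\eta,g^{-1}v)\,\|g^{-1}v\|^{-2}.
\]
Under left translation by $\bB$ this function is multiplied by $\overline{2\rho}=\delta_\bB^{1/2}\rho^{-1}\bar\rho$. So $f_\eta\in V_0$. The map $\eta\mapsto f_\eta$ is $K$-equivariant and non-zero, hence it spans the cohomology.

Now let $\eta$ span $\Lambda^b\h$. It is $\bH$-invariant, and $B(\eta,v)\neq0$ because $\h\cap\mathfrak n^\perp=\h\cap\mathfrak b=0$. Therefore
\[
\Lambda(f_\eta)=B(\eta,v)\int_\bH\|h^{-1}v\|^{-2}\,dh\neq0 .
\]
By multiplicity one \cite{SZ} and Step 1, $Z_0$ is a non-zero multiple of $\Lambda$. So $Z_0(f_\eta)\neq0$, which is the claim.
\end{proof}

\subsection{Proof of Thm.\ \ref{t:cup}}
In the linear case put $\sigma=\Psi$. In the orthogonal case let $\sigma$ be the globally generic cuspidal representation of $G(\A_F)$ whose lift is $\Psi$ \cite{GRS}. The lift is compatible with the local correspondence at all places \cite{CKPSS,JiS}. So $\sigma_{v_0}$ is supercuspidal, and $\sigma_\infty$ is the tempered principal series with exponents $c$. Let $I=\Ind_Q^H\tau$, with $\tau$ in its Whittaker model.

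At $\iota$, the representation $V=\sigma_\infty\hat\otimes I_\infty$ has the parameters $\lambda=(c,a+s_j)$ and $-\mu=(c,a-s_j)$. Since $\Psi$ is adapted, they lie in the same open chamber, and the alternation with the $c$ persists when $a$ is replaced by $a\pm s_j$. Write $E=E_\sigma\otimes E_\tau$. By the classical branching laws, $E$ has a non-zero $H_\infty$-invariant form $\ell$, which we take to be defined over $\Qb$. The highest weight of $E_\sigma$ is regular.

For a reductive group $R$ over $F$, let $S_R$ be the quotient of $R(F)\backslash R(\A_F)$ by a maximal compact subgroup of $R_\infty$. Let $b_R$ be $d$ times the number of positive roots. Then $\dim S_H=b_G+b_H=b$. In the linear case we also divide $S_G$ by the central subgroup $\R_{>0}$. This affects neither the cohomology without supports nor the lowest relative Lie algebra cohomology. The map $S_H\to S_G$ is proper at each finite level.

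\emph{Step 1: A rational cuspidal class.} Let $e$ be the projector onto the part of a smooth representation which is supercuspidal at $v_0$. It is defined over $\Qb$. By \cite{Fra,FS} the complement of the cuspidal cohomology in $H^*(S_G,E_\sigma)$ consists of subquotients of parabolically induced representations. So $eH^*$ is cuspidal. Cuspidal cohomology embeds in $H^*_c$ by \cite{Bor}, and Poincar\'e duality gives $eH_c^*=eH^*_{\rm cusp}$.

This module is semisimple and defined over $\Qb$, hence so is its $\sigma_f$-isotypic part in degree $b_G$. As $E_\sigma$ is regular, $\sigma_\infty$ is the only unitary representation which contributes \cite{VZ}. So this part is ${\rm Hom}(\sigma,\mathcal A_{\rm cusp}(G))\otimes\sigma_f$. The $\Qb$-valued Whittaker functions are a $\Qb$-structure on $\sigma_f$, and the multiplicity space inherits a $\Qb$-structure. We fix a rational vector in it on which the global Whittaker coefficient is non-zero. Each $\Qb$-valued Whittaker function $W_f$ of $\sigma_f$ now gives a $\Qb$-rational class in $H_c^{b_G}(S_G,E_\sigma)$. None of this depends on $\tau$.

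\emph{Step 2: The cuspidal support is determined by the Hecke eigenvalues.} We claim that every cuspidal datum of $H$ with the Satake parameters of $(M,\tau)$ at almost all places is conjugate to $(M,\tau)$. In the linear case this is \cite[Thm.\ 4.4]{JS1}.

In the orthogonal case consider a datum $\bigotimes_i\varrho_i\|\det\|^{t_i}\otimes\varrho_0$ on $\prod_i\GL_{m_i}\times\SO_{2m}$, with all $\varrho_i$ unitary and $t_i\in\R$. At a place with residue field of size $\mathsf q$, the Satake eigenvalues $\alpha$ of $I$ satisfy $|\log_{\mathsf q}|\alpha||>s_1-\frac12$. Those of the unitary representation $\varrho_0$ satisfy $|\log_{\mathsf q}|\alpha||\leq m-1$. Hence $m=0$. After conjugation in ${\rm O}_{2N}$ we may assume all $t_i\geq0$, and then $t_i>s_1-1$. Comparing the eigenvalues of absolute value less than $1$ and using \cite{JS1} again, we find that the datum is $(M,\tau)$. Finally, an element of ${\rm O}_{2N}\smallsetminus\SO_{2N}$ changes the Satake classes in $\SO_{2N}(\C)$, since they have no eigenvalue $\pm1$. This proves the claim.

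\emph{Step 3: A rational Eisenstein class.} Let $\mathcal E\subset H^{b_H}(S_H,E_\tau)$ be the generalized eigenspace for the Hecke eigenvalues of $I$ at almost all places. It is defined over $\Qb$. By Step 2, \cite[Thm.\ 18]{Fra} and \cite[Thm.\ 1.4]{FS}, it is the cohomology of the space spanned by the Laurent coefficients of the Eisenstein series of $(Q,\tau)$ at our point $(s_j)$.

This point lies in the domain of absolute convergence. So the space is isomorphic to $\Ind_Q^H(\tau\otimes\mathcal S)$, where $\mathcal S$ is the polynomial algebra which accounts for the derivatives in the parameter. Its cohomology in degree $b_H$ is that of the submodule $I$, cf.\ \cite[pp.\ 256--257]{Fra}. Hence every class in $\mathcal E$ is represented by an Eisenstein series ${\rm Eis}(f)$ with $f$ a cocycle for $I\otimes E_\tau$.

Pull back to $Q(F)\backslash H(\A_F)/K_H$. The cohomology of this space is induced from $\bigoplus_wH^{*-l(w)}(S_M,E_w)$, where the $E_w$ are Kostant's modules, and this identification is defined over $\Qb$. See \cite[Ch.\ 4]{HR} or \cite[\S2.1]{GL}. The class of ${\rm Eis}(f)$ pulls back to the class of its constant term \cite[Satz 1.10]{Schw}. The constant term is $f$ plus terms on which the centre of $M(\A_f)$ acts by other characters, since the point $(s_j)$ is regular. Projecting onto the central character of $f$ gives a map on $\mathcal E$, defined over $\Qb$, which takes the class of ${\rm Eis}(f)$ to the class of $f$ in the representation induced from $H^{b_M}_{\rm cusp}(S_M,E_w)$. In particular this map is injective.

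The generators which define the $p(\tau_j)$ give a generator of the cohomology of $I_\infty\otimes E_\tau$ in degree $b_H$. Combine it with a $\Qb$-valued section $f_f\in I_f$. By the preceding paragraph, the resulting Eisenstein class is $\prod_jp(\tau_j)$ times a $\Qb$-rational class.

\emph{Step 4: The cup product.} Restrict the class of Step 1 to $S_H$, multiply it by the class of Step 3, apply $\ell$ and integrate. The result lies in $\Qb\cdot\prod_jp(\tau_j)$. We use Haar measures which give rational volumes to compact open subgroups. By \cite{Bor} the result is then, up to a rational factor, a sum of integrals $\int_{H(F)\backslash H(\A_F)}\varphi(h)\,{\rm Eis}(f)(h)\,dh$ over the components of the two archimedean generators.

Replace $\tau$ by $\tau\|\det\|^z$. These integrals unfold to products of local integrals $Z_v(z)$, times the Whittaker coefficient fixed in Step 1. The product over $v\notin S$ equals $\Theta(\tau)$ at $z=0$. In the linear case this is the Rankin--Selberg theory together with \cite[Prop.\ 7.1.4]{Sha}. In the orthogonal case it is \cite[Part B]{GPSR}, see also \cite{Gin}.

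Let $v\in S$ be finite. Embed $\GL_N$ as $H$, resp.\ as $M$. The restrictions to $\GL_N(F_v)$ of the Whittaker functions of $\sigma_v$ include all those which are compactly supported modulo the unipotent subgroup \cite{BZ}. (In the orthogonal case, use that the mirabolic subgroup of $\GL_{N+1}$ is a quotient of the Siegel parabolic subgroup of $G$.) The same then holds for $\Qb$-valued functions. Choose $W_v$ so that its restriction is supported near $1$. In the linear case choose $f_v$ with non-zero Jacquet integral at $1$. That integral is a finite sum, hence algebraic. In the orthogonal case choose $f_v$ supported in a small neighbourhood of $Q(F_v)$ and non-zero at $1$. Then $Z_v(z)$ is a non-zero algebraic constant.

The global integral is holomorphic at $z=0$ and continuous in the archimedean data, and $\Theta(\tau)\neq0$. So $Z=Z_\infty(0)$ is a continuous $\bH$-invariant form on $V$. It is non-zero, because the archimedean integrals have no common zero \cite{JS2,Sou}. By Lem.\ \ref{l:arch} the cup product equals $C\cdot\Theta(\tau)$, up to a factor in $\Qb^\times$, where $C\neq0$ depends only on the choices in Step 1 and on the archimedean generators. Thus $[\Theta(\tau)]+[C]=\sum_j[p(\tau_j)]$, with the same $C$ for $\tau$ and $\tau'$. The theorem follows. \qed

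\section{Period relations for cuspidal representations}

We put $\gamma_N:=25N^2$.

\subsection{Rankin--Selberg $L$-functions}
The next proposition is close to results of Lin and Chen. The exchange of two characters at one place is Lin's argument \cite{Lin1,Lin2}, and \eqref{e:rs} is a form of Chen's cross-ratio formula \cite{Che}. We include a proof because we need the statement without self-duality.

\begin{prop}\label{p:RS}
Let $\Pi$ be regular and $4\gamma_N$-spaced, of rank $n\leq N$. There is a unique datum $X(\Pi)$ with the exponents of $\Pi$, such that $L^S(s,\Pi\otimes\chi)$ has the periods of $X(\Pi)\otimes\chi$ whenever $\Pi\otimes\chi$ is $\gamma_N$-critical. If $\Pi'$ is a second such representation and $\Pi\times\Pi'$ is $\gamma_N$-critical, then $L^S(s,\Pi\times\Pi')$ has the periods of $X(\Pi)\otimes X(\Pi')$.
\end{prop}

\begin{proof}
Uniqueness follows from Lem.\ \ref{l:uniq}. Let $\Pi_0$ be monomial with $\Pi_{0,\infty}\cong\Pi_\infty$, and put $P=P(\Pi,\Pi_0)$. If $\Pi'$ is regular and $\Pi\times\Pi'$ has a critical point $s$, put
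\[
D(\Pi'):=[L^S(s,\Pi\times\Pi')]-[L^S(s,\Pi_0\times\Pi')].
\]
By Thm.\ \ref{t:rag} this does not depend on $s$. For $n=1$ we take $\Pi_0=\Pi$, and then $D=0$. So let $n\geq2$.

Let $\Pi_2,\dots,\Pi_k$ be regular, with $k\leq N+2$. Suppose that $\Pi\boxplus\Pi_2^\vee\boxplus\dots\boxplus\Pi_k^\vee$ is $\gamma_N$-spaced and of rank at most $2N+1$. We can choose the $s_j$ of the linear case to be at most $10N^2$. By Lem.\ \ref{l:aux} there is an auxiliary $\Psi$ whose negated exponents alternate with the exponents of this sum, at distance greater than $10N^2$. For any such $\Psi$, Thm.\ \ref{t:cup} gives
\begin{equation}\label{e:key}
D(\Pi_2)+\dots+D(\Pi_k)=D(\Psi)-P .
\end{equation}

\emph{Step 1.} Let $\Pi\otimes\chi$ be $\gamma_N$-critical. The \emph{position} of $\chi$ is the element $I\in\{0,\dots,n\}^\Sigma$ with $I_\iota=\#\{i: a_{\iota,i}+b_\iota>0\}$. Take $k=2$. In the gap which contains $-b_\iota$, we can place the numbers $-c$ within distance $10N^2+1$ of the ends of the gap, or far out at an unbounded end. So one $\Psi$ serves for any two characters with the same position. By \eqref{e:key}, $D(\chi)=D(I)$ depends only on the position.

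\emph{Step 2.} Let $I,I'$ be two positions. As $\Pi$ is $4\gamma_N$-spaced, they are the positions of characters $\chi,\chi'$ with integral exponents such that $\Pi\boxplus\chi^{-1}\boxplus\chi'^{-1}$ is $\gamma_N$-spaced. If we exchange the exponents of $\chi$ and $\chi'$ at one place, the same $\Psi$ still serves. Hence $D(I)+D(I')$ does not change when $I_\iota$ and $I'_\iota$ are exchanged. So $D(I)$ is a sum of functions of the single $I_\iota$. This means that there are $\kappa,u_{\iota,i}\in\cP$ with
\[
D(\chi)=\kappa+\sum_{\iota\in\Sigma}\sum_i\sgn(a_{\iota,i}+b_\iota)\,u_{\iota,i}.
\]

\emph{Step 3.} Let $\Pi'$ be regular and $\gamma_N$-spaced, of rank $n'\leq N+1$, and let $\Pi\times\Pi'$ be $\gamma_N$-critical. Let $\chi_j$ have the exponent $a'_{\iota,j}$ at each $\iota\in\Sigma$. Apply \eqref{e:key} to $\Pi'$ and to $\chi_1,\dots,\chi_{n'}$, with the same $\Psi$. We get
\begin{equation}\label{e:rs}
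D(\Pi')=\sum_jD(\chi_j)=n'\kappa+\sum_{\iota\in\Sigma}\sum_{i,j}\sgn(a_{\iota,i}+a'_{\iota,j})\,u_{\iota,i}.
\end{equation}

\emph{Step 4.} Write $D_j$ for the value of $D$ at the constant position $j$. Take $k=1$, and place the numbers $-c$ near the middle of the gaps of $\Pi$, or far out. Then \eqref{e:key} and \eqref{e:rs} give $P=D(\Psi)=D_0+\dots+D_n$. On the other hand, Thm.\ \ref{t:GL} gives $P=D_1+\dots+D_{n-1}$. Since $D_0+D_n=2\kappa$, we obtain
\begin{equation}\label{e:P}
\kappa=0,\qquad P=\sum_{\iota\in\Sigma}\sum_{i\neq j}\sgn(a_{\iota,i}-a_{\iota,j})\,u_{\iota,i}.
\end{equation}

Define $X(\Pi)$ from the datum of $\Pi_0$ by adding $u_{\iota,i}$ to the entry paired with $a_{\iota,i}$, for $\iota\in\Sigma$. Step 2 and Lem.\ \ref{l:mon} prove the first assertion. For the second, pass from $\Pi\times\Pi'$ to $\Pi_0\times\Pi'$ and then to $\Pi_0\times\Pi_0'$. Use \eqref{e:rs} for $\Pi$ in the first passage and for $\Pi'$ in the second, and conclude by Lem.\ \ref{l:mon}.
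\end{proof}

By Lem.\ \ref{l:uniq}, the datum $X(\Pi)$ does not depend on $N$, and $X(\Pi\otimes\chi)=X(\Pi)\otimes\chi$. Its entries are the pairs $(a_{\iota,i},[q_{\iota,i}])$ of the introduction.

\subsection{Exterior square $L$-functions}
The following is Thm.\ B.

\begin{thm}\label{t:ext}
Let $\Pi$ be regular of rank $n$, with $2\leq n\leq N$. Assume that $\Pi$ is $20\gamma_N$-spaced and that $\Lambda^2\Pi$ is $20\gamma_N$-critical. Let $s_1\in\{2N,2N+\frac12\}$ be congruent to the exponents modulo $\Z$. Then $L^S(s,\Pi,\Lambda^2)$ has the periods of $\Lambda^2X(\Pi)$ at $s=1+2s_1$.
\end{thm}

\begin{proof}
We keep the notation of the last proof. At each $\iota$ the numbers $|a_{\iota,i}|$ differ by at least $20\gamma_N$. By Lem.\ \ref{l:aux} there is an auxiliary $\Psi$ of the orthogonal case, of rank $2n$, whose positive exponents lie as follows: one is far above all $|a_{\iota,i}|$, and the others are within $\frac12$ of the midpoints between consecutive $|a_{\iota,i}|$. It is adapted to $\Pi\|\det\|^{s_1}$. Thm.\ \ref{t:cup} gives
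\[
[L^S(1+2s_1,\Pi,\Lambda^2)]-[L^S(1+2s_1,\Pi_0,\Lambda^2)]=D(\Psi)-P .
\]
As $\gamma_{2N}=4\gamma_N$, formula \eqref{e:rs} applies to $\Psi$, with $2N$ in place of $N$. We drop $\iota$ from the notation. The coefficient of $u_i$ in $D(\Psi)$ is
\[
2\sgn(a_i)\,\#\{j:c_j<|a_i|\}=2\sgn(a_i)\,\#\{j:|a_j|<|a_i|\}=\sum_{j\neq i}\big(\sgn(a_i+a_j)+\sgn(a_i-a_j)\big).
\]
Subtracting \eqref{e:P} leaves
\[
D(\Psi)-P=\sum_{\iota\in\Sigma}\sum_{i<j}\sgn(a_{\iota,i}+a_{\iota,j})\,(u_{\iota,i}+u_{\iota,j}).
\]
Now apply Lem.\ \ref{l:mon} to $\Pi_0$.
\end{proof}

\section{Period relations for compatible systems}\label{s:sys}

By a \emph{polarized system} over $F$ we mean a pure, totally odd, polarizable, weakly compatible system $\cR$ of $\ell$-adic representations \cite[\S\S2.1, 5.1]{BLGGT}, with an embedding of its coefficient field in $\C$. If its weight is $w$, its exponents are the numbers $\frac w2-h$ for its Hodge--Tate numbers $h$, and $L^S(s,\cR)$ is its usual $L$-function at $s+\frac w2$. It is \emph{regular} if the exponents at each $\iota$ are distinct.

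A cohomological conjugate self-dual cuspidal $\Pi$ has a polarized system $\cR_\Pi$ with the same exponents and the same $L$-function, see \cite[Thm.\ 2.1.1]{BLGGT} and \cite[\S1]{PT}. Total oddness means that the pairing between $\cR$ and $\cR^c$ is symmetric. So polarized systems are stable under duals, tensor products, exterior and symmetric powers, and base change to CM-fields.

We use the following theorem of Patrikis and Taylor \cite[Thm.\ 2.1]{PT}, combined with solvable descent \cite[Lem.\ 2.2.2]{BLGGT}.

\begin{thm}\label{t:PT}
Given finitely many regular polarized systems over $F$, there is a Galois CM-extension $F'/F$ with the following property. Over every intermediate field $F_1$ with $F'/F_1$ solvable, each of the systems is a direct sum of systems attached to cohomological cuspidal representations.
\end{thm}

Induction theorems have been applied to critical values of potentially automorphic motives before, for instance in \cite{BG}. We need to know in addition that the periods descend to $F$.

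\begin{prop}\label{p:sys}
Let $\cR,\cR'$ be $4\gamma_N$-spaced polarized systems of ranks at most $N$, and let $\chi$ denote a character.
\begin{enumerate}
\item There is a unique datum $X(\cR)$ with the exponents of $\cR$, such that $L^S(s,\cR\otimes\chi)$ has the periods of $X(\cR)\otimes\chi$ whenever it is $\gamma_N$-critical.
\item If $\cR\otimes\cR'\otimes\chi$ is $\gamma_N$-critical, its $L$-function has the periods of $X(\cR)\otimes X(\cR')\otimes\chi$.
\item If $\cR$ is $20\gamma_N$-spaced and $\Lambda^2\cR\otimes\chi^2$ is $20\gamma_N$-critical, then $L^S(s,\Lambda^2\cR\otimes\chi^2)$ has the periods of $\Lambda^2X(\cR)\otimes\chi^2$ at $s=4N+1$ or at $s=4N+2$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $F'$ for $\cR$ and $\cR'$ by Thm.\ \ref{t:PT}. If $F'/F_1$ is solvable, $\cR|_{F_1}$ corresponds to a sum of $4\gamma_N$-spaced regular representations. Let $X_{F_1}$ be the union of their data. Applying Prop.\ \ref{p:RS} and Thm.\ \ref{t:ext} to the summands and their twists, we see that (1)--(3) hold over $F_1$ with these data. The point in (3) depends only on the class of the exponents of $\cR\otimes\chi$ modulo $\Z$.

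For $g\in\Gal(F'/F)$, the twists of $\cR|_{F'}$ by $\chi$ and by $\chi^g$ have the same $L$-function. By \eqref{e:func} and Lem.\ \ref{l:uniq}, $X_{F'}$ is invariant under $g$. So it is the pull-back $X|_{F'}$ of a datum $X$ over $F$.

We show that $X_{F_1}=X|_{F_1}$, by induction on $[F':F_1]$. Choose $F_1\subset F_2\subset F'$ with $F_2/F_1$ cyclic of prime degree $p$, and let $\nu$ generate its character group. For a character $\chi$ of $F_1$ we have
\[
L^S(s,\cR|_{F_2}\otimes(\chi\circ N_{F_2/F_1}))=\prod_{j=0}^{p-1}L^S(s,\cR|_{F_1}\otimes\chi\nu^j).
\]
Since $X_{F_2}=X|_{F_2}$, this gives $p\,c(X|_{F_1}\otimes\chi)=p\,c(X_{F_1}\otimes\chi)$ for all $\gamma_N$-critical twists. Divide by $p$ and apply Lem.\ \ref{l:uniq}.

By Solomon's induction theorem \cite[Thm.\ 8.10]{Isa}, the trivial character of $\Gal(F'/F)$ is a sum $\sum_jm_j\Ind_{\Gal(F'/F_j)}\mathbf 1$ with $m_j\in\Z$ and $F'/F_j$ solvable. Each $L$-function in (1)--(3) is therefore the product of the $m_j$-th powers of the corresponding $L$-functions over the $F_j$. The class of the value over $F_j$ is $[F_j:F]$ times the asserted class. As $\sum_jm_j[F_j:F]=1$, the assertions hold with $X(\cR)=X$. Uniqueness follows from Lem.\ \ref{l:uniq}.
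\end{proof}

By uniqueness, $X(\cR)$ depends neither on $N$ nor on $F'$, and $X(\cR_\Pi)=X(\Pi)$.

\section{The main theorems}\label{s:main}

\subsection{Periods of exterior and symmetric powers}
Let $\cR_1,\dots,\cR_m$ be polarized systems over $F$, of ranks $n_j$ and with exponents $a_{\iota,j,i}$. We call them \emph{$\gamma$-generic} if
\[
\Big|\sum_{j,i}c_{j,i}\,a_{\iota,j,i}\Big|\geq\gamma
\]
for all $\iota$ and all non-zero integral vectors $c$ such that $|c_{j,i}|\leq\gamma$ and $\sum_ic_{j,i}=0$ for each $j$. The exponents lie in $\frac12\Z$, so this excludes finitely many affine hyperplanes. A representation of $\prod_j\GL_{n_j}$ is \emph{basic} if it is an external tensor product of basic representations. Its weights have multiplicity one.

\begin{thm}\label{t:lambda}
Let $r$ be basic. There is a $\gamma$, depending only on $r$, such that for all $\gamma$-generic polarized systems over any CM-field
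\[
X\big(r(\cR_1,\dots,\cR_m)\big)=r\big(X(\cR_1),\dots,X(\cR_m)\big).
\]
\end{thm}

\begin{proof}
Finitely many representations occur below. They depend only on $r$, and each has a central character. Let $N$ bound their dimensions. We take $\gamma$ so large that two different weights of any one of them give exponents which differ by at least $60\gamma_N$.

\emph{Step 1: Exterior powers.} Let $\cR$ be one of the systems, of rank $n$. Fix $\iota$. The datum $X_k:=X(\Lambda^k\cR)$ consists of pairs $(a_I,q_I)$, where $I\subset\{1,\dots,n\}$ has $k$ elements and $a_I=\sum_{i\in I}a_i$. We have $q_\emptyset=0$.

Let $e_k$ be the elementary symmetric polynomials. Comparing coefficients in the identity $\prod_i(1+x_it)\prod_i(1-x_it)=\prod_i(1-x_i^2t^2)$ gives
\[
\tfrac12\big(e_k(x)^2-e_k(x^2)\big)=\sum_{j\geq1}(-1)^{j-1}e_{k+j}(x)\,e_{k-j}(x).
\]
In terms of representations,
\[
\Lambda^2(\Lambda^k)\oplus\bigoplus_{j\geq2\text{ even}}\Lambda^{k+j}\otimes\Lambda^{k-j}\ \cong\ \bigoplus_{j\geq1\text{ odd}}\Lambda^{k+j}\otimes\Lambda^{k-j}.
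\]
Let $1\leq k\leq n-1$. Apply both sides to $\cR$ and twist by $\chi^2$, where $\chi$ has integral exponents and the twist is $20\gamma_N$-critical. We use Prop.\ \ref{p:sys}\,(3) for the system $\Lambda^k\cR$, and Prop.\ \ref{p:sys}\,(2) at the same point for the other summands. It follows that the two data
\[
\Lambda^2X_k\oplus\bigoplus_{j\geq2\text{ even}}X_{k+j}\otimes X_{k-j}\qquad\text{and}\qquad\bigoplus_{j\geq1\text{ odd}}X_{k+j}\otimes X_{k-j}
\]
satisfy the hypothesis of Lem.\ \ref{l:uniq}.

Let $|J|=k-1$, let $x\neq y$ lie outside $J$, and consider the exponent $2a_J+a_x+a_y$. By genericity, it equals $a_I+a_{I'}$ with $|I|+|I'|=2k$ only if $I\cap I'=J$ and $I\cup I'=J\cup\{x,y\}$. So it occurs once in $\Lambda^2X_k$, once in $X_{k+1}\otimes X_{k-1}$, and in no other summand. Lem.\ \ref{l:uniq} gives
\[
q_{J\cup\{x\}}+q_{J\cup\{y\}}=q_{J\cup\{x,y\}}+q_J .
\]
By induction on $|I|$ we get $q_I=\sum_{i\in I}q_{\{i\}}$. This says that $X(\Lambda^k\cR)=\Lambda^kX(\cR)$.

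\emph{Step 2: Symmetric powers.} For $k\geq1$ we have $\sum_j(-1)^j\Lambda^j\otimes\Sym^{k-j}=0$ in the representation ring. By Prop.\ \ref{p:sys}\,(2) and Lem.\ \ref{l:uniq}, the alternating sum over $j$ of the entries paired with a given exponent in $X(\Lambda^j\cR)\otimes X(\Sym^{k-j}\cR)$ is zero. The same is true of the data $\Lambda^jX(\cR)\otimes\Sym^{k-j}X(\cR)$. By Step 1 and induction on $k$, the terms with $j\geq1$ agree. Since the exponents of $\Sym^k\cR$ have multiplicity one, we get $X(\Sym^k\cR)=\Sym^kX(\cR)$.

\emph{Step 3: Tensor products and duals.} If $\cR$, $\cR'$ and $\cR\otimes\cR'$ are $4\gamma_N$-spaced of ranks at most $N$, then $X(\cR\otimes\cR')=X(\cR)\otimes X(\cR')$ by Prop.\ \ref{p:sys}\,(1) and (2). Applied to $\Lambda^n\cR\otimes\cR^\vee\cong\Lambda^{n-1}\cR$, this gives $X(\cR^\vee)=X(\cR)^\vee$. Step 2 for $\cR^\vee$ now covers $(\Sym^k)^\vee$. The same rule covers powers of the determinant and, by induction on $m$, external tensor products.
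\end{proof}

\subsection{Critical values}

\begin{thm}\label{t:main}
Let $r=r'\otimes r''$, where $r',r''$ are basic representations of $\prod_{j=1}^m\GL_{n_j}$. If $m=1$, we also allow $r$ to be their Cartan product. There is a $\gamma$, depending only on $r$, with the following property. Let $\cR_1,\dots,\cR_m$ be $\gamma$-generic polarized systems over a CM-field, and let $r(\cR_1,\dots,\cR_m)\otimes\chi$ be $\gamma$-critical. Then its $L$-function has the periods of $r(X(\cR_1),\dots,X(\cR_m))\otimes\chi$ at every critical point.
\end{thm}

\begin{proof}
For $r'\otimes r''$, apply Prop.\ \ref{p:sys}\,(2) to the systems $r'(\cR_1,\dots,\cR_m)$ and $r''(\cR_1,\dots,\cR_m)$, and then Thm.\ \ref{t:lambda}.

Up to duals and determinants, a Cartan product which is not itself basic is one of
\begin{gather*}
\Lambda^k\otimes\Lambda^l-\Lambda^{k+1}\otimes\Lambda^{l-1}\quad(k\geq l),\qquad\sum_{j\geq0}(-1)^j\,\Sym^{k-j}\otimes\Lambda^{l+j}\quad(l\geq1),\\
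\Sym^k\otimes(\Sym^l)^\vee-\Sym^{k-1}\otimes(\Sym^{l-1})^\vee,
\end{gather*}
by Pieri's rule. Every weight of one of these terms is a weight of the Cartan product. So the critical points of the Cartan product are critical for each term, and we apply the first case term by term.
\end{proof}

\begin{proof}[Proof of Thm.\ A]
Take $m=1$ and $\cR_1=\cR_\Pi$ in Thm.\ \ref{t:main}. The conditions of being $\gamma$-generic and $\gamma$-critical exclude finitely many affine hyperplanes for $(a_\iota,b_\iota)$. For $n=3$, every irreducible representation is the Cartan product of some $\Sym^k$ and $(\Sym^l)^\vee$, up to a power of the determinant.
\end{proof}

\subsection{Shimura varieties and motives}

\begin{proof}[Proof of Thm.\ C]
The system $\cR_\Pi^g$ has the datum $X(\Pi)_{\iota g}$ at $\iota$, by \eqref{e:func} and uniqueness. Complex conjugation is central in $\Gal(F/\Q)$, so for fixed $\iota$ the embeddings $\iota g$, $g\in\Sigma$, belong to different places. The linear forms in the genericity condition for the family $(\cR_\Pi^g)_{g\in\Sigma}$ are therefore non-zero on the space of exponents of $\Pi$. So the hypotheses of Thm.\ \ref{t:main} exclude finitely many affine hyperplanes. Apply that theorem to the external tensor product of the $\Lambda^{r_g}$.
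\end{proof}

If $F$ is not Galois over $\Q$, the same proof applies over its Galois closure, with the periods of the base changes of $\cR_\Pi$ along the elements of $\Sigma$.

\begin{proof}[Proof of Thm.\ D]
Let $\cR$ be the system of $\M$. By the hypothesis, Lem.\ \ref{l:del} and Prop.\ \ref{p:sys}\,(1), we have
\[
c(X(\cR)\otimes\chi')=c(X(\M)\otimes\chi')+\kappa(\M)
\]
for all characters $\chi'$ such that $\cR\otimes\chi'$ is $\gamma_n$-critical. Lem.\ \ref{l:uniq} gives $\kappa(\M)=0$ and $X(\cR)=X(\M)$. Then $\kappa(r(\M)\otimes\M(\chi))=0$ as well. So the class of the $L$-value given by Thm.\ \ref{t:main} is the class of Deligne's period given by Lem.\ \ref{l:del}.
\end{proof}

\end{document}
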